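\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\var}{\varepsilon}
\newcommand{\dbar}{\overline\partial}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\re}{\operatorname{Re}}
\begin{document}
\title{\bf The Narasimhan--Seshadri theorem for Hilbert bundles\thanks{2020 Mathematics Subject Classification 32L05, 53C07, 14H60, 47A68}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We define stability for holomorphic Hilbert bundles over a compact Riemann surface of genus at least two. We prove that a bundle has a hermitian metric of constant curvature if and only if it is polystable, and metrics of nearly constant curvature if and only if it is semistable. We also determine which projective unitary representations correspond to stable bundles. Over complex surfaces the analogous theorem fails: the existence of a Hermite--Einstein metric depends on the K\"ahler form and not only on its class.
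\end{abstract}

\section{Introduction}

On a compact Riemann surface the only obstruction to solving Poisson's equation is the mean value of the right hand side. In Lempert's noncommutative potential theory [L], hermitian metrics take the place of functions and curvature takes the place of the Laplacian. The counterpart of this fact is then the theorem of Narasimhan and Seshadri [NS, Do1]: a holomorphic vector bundle of finite rank has a metric of constant curvature if and only if it is polystable.

The setting of [L], however, is bundles whose fibers are Hilbert spaces. For these Lempert solved the Dirichlet problem on the disc, and Wu [W] on bordered surfaces, where there is no obstruction. Over closed surfaces Liu and Ma [LM1, LM2] have constructed Hilbert bundles of constant curvature as limits of stable bundles. They point out that no working definition of stability is available in infinite rank. In this paper we give such a definition and prove the Narasimhan--Seshadri theorem for arbitrary Hilbert bundles.

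Let $D$ be the unit disc and $X=D/\Gamma$ a compact Riemann surface of genus $g\ge2$. On $X$ and its unramified covers we use the coordinate $z=x+iy$ of $D$ and the Poincar\'e metric, with area element and Laplacian
\[
d\sigma=4(1-|z|^2)^{-2}dxdy,\qquad \Delta=(1-|z|^2)^2\partial_z\partial_{\bar z}.
\]
Norms of forms are normalized by $|d\bar z|=1-|z|^2$. A Hilbert bundle $E\to X$ has a complex Hilbert space $V\ne0$ as fiber, and holomorphic transition functions with values in $\GL(V)$. A metric is locally given by $h(u,v)=\langle Pu,v\rangle$, where $P$ takes positive invertible values. Regularity always refers to the operator norm, and metrics are smooth unless we say otherwise. The curvature of $h$ is the $h$--self adjoint endomorphism
\[
K^h=-(1-|z|^2)^2(P^{-1}P_z)_{\bar z}.
\]
We fix a metric $h$ on $E$. Any two metrics are uniformly equivalent, so the notions below will not depend on this choice.

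Let $f\colon Y\to X$ be a connected finite unramified cover and $L\to Y$ a holomorphic line bundle. We always endow $L$ with a metric of constant curvature. The constant is the slope $\mu(L)=\deg L/(g(Y)-1)$; thus on $X$ our slopes are the usual ones divided by $g-1$. Mumford's stability forbids holomorphic maps from bundles of too large slope. We shall require that such maps be quantitatively far from holomorphic. For $\lambda\in\bR$ let $c^+(\lambda)\le\infty$ be the best constant in the inequality
\[
\sup_Y|\varphi|\le c\,\sup_Y|\dbar\varphi|, \tag{1.1}
\]
when $f$ ranges over all covers as above, $L$ over line bundles with $\mu(L)\ge\lambda$, and $\varphi$ over smooth homomorphisms $L\to f^*E$. Define $c^-(\lambda)$ likewise, using $\mu(L)\le\lambda$ and $\varphi\colon f^*E\to L$. Thus $c_E^+(\lambda)=c^-_{E^*}(-\lambda)$.

We call $E$ {\sl semistable} of slope $\mu$ if $c^\pm(\mu\pm\delta)<\infty$ for all $\delta>0$, and {\sl polystable} of slope $\mu$ if
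\[
c^\pm(\mu\pm\delta)=O(1/\delta)\qquad\text{as }\delta\searrow0.
\]
Testing with genuine subbundles of finite rank would not be enough, see Proposition 7.1.

There is also a criterion in terms of holomorphic sections. Fix a line bundle $A\to X$ of slope $1$, and let $\Sym^nE$ be the Hilbert symmetric power. Let $M_E(n,k)\le\infty$ be the least $M$ such that every vector $w$ in $\Sym^nE\otimes A^k$ is a value of a global holomorphic section $t$ with $\sup|t|\le M|w|$. By the open mapping theorem and the compactness of $X$, $M_E(n,k)$ is finite exactly when $\Sym^nE\otimes A^k$ is spanned by global sections.

\begin{thm}
For a Hilbert bundle $E\to X$ and $\mu\in\bR$ the following are equivalent:

(i) $E$ has a metric $H$ with $K^H=\mu$.

(ii) $E$ is polystable of slope $\mu$.

(iii) There is a $C$ such that $M_E(n,4-\lfloor n\mu\rfloor)\le C^n$ and $M_{E^*}(n,4-\lfloor-n\mu\rfloor)\le C^n$ for $n\ge1$.

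(iv) The pullback of $E$ to $D$ has a holomorphic trivialization in which $h$ satisfies $a^{-1}\le(1-|z|^2)^{-\mu}P\le a$ with some constant $a$.

\noindent More precisely, let
\[
\kappa=\liminf_{\delta\searrow0}\ \frac\delta2\max\{c^+(\mu+\delta),c^-(\mu-\delta)\}.
\]
If $\kappa<\infty$, there is an $H$ as in (i) with $\kappa^{-4}h\le H\le\kappa^4h$. Conversely, if $H$ is as in (i) and $a^{-1}h\le H\le ah$, then $\kappa\le a$.
\end{thm}

In finite rank, Theorem 1.1 together with [NS] shows that (ii) is the usual polystability. The estimate for $H$ involves neither the rank nor $X$. As an application, (iv) holds for the flat bundle of any uniformly bounded representation $\Gamma\to\GL(V)$. Such a bundle is therefore holomorphically isomorphic to a flat unitary bundle, although the representation need not be similar to a unitary one [P].

For a general $E$ put
\[
\mu_{\min}=\sup\{\lambda\colon c^-(\lambda)<\infty\},\qquad \mu_{\max}=\inf\{\lambda\colon c^+(\lambda)<\infty\}.
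\]

\begin{thm}
Every Hilbert bundle $E\to X$ satisfies
\[
\mu_{\min}=\sup\{a\colon K^H\ge a\text{ for some }H\}=\sup\{k/n\colon \Sym^nE\otimes A^{-k}\text{ is spanned}\},
\]
and for every $\eta>0$ it has a metric with $\mu_{\min}-\eta\le K^H\le\mu_{\max}+\eta$. In particular, $E$ is semistable of slope $\mu$ if and only if it has metrics whose curvatures tend uniformly to $\mu$. It has a metric with $K^H\ge a$ for some $a>0$ if and only if it is ample, in the sense that some $\Sym^nE\otimes A^{-1}$ is spanned.
\end{thm}

In finite rank $\mu_{\min},\mu_{\max}$ are the extreme Harder--Narasimhan slopes. Their description through curvature is then known, in all dimensions, see Li, Zhang and Zhang [LZZ]. The statement on ampleness is then due to Umemura and to Campana and Flenner [U, CF].

Next we turn to representations, and for this we assume $V$ separable. Choose a branch $j_\gamma$ of $(\gamma')^{-\mu/2}$ for each $\gamma\in\Gamma$, with $j_\gamma=1$ if $\mu=0$. A {\sl $\mu$--representation} is a map $\rho$ from $\Gamma$ to the unitary group of $V$ such that
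\[
\gamma(z,v)=(\gamma z,j_\gamma(z)\rho(\gamma)v)
\]
defines an action on $D\times V$. It is a projective unitary representation, and an ordinary one if $\mu=0$. The metric $(1-|z|^2)^\mu\langle\,,\rangle$ descends to the quotient $E_\rho\to X$ and has curvature $\mu$. Let $\cM_\rho$ be the von Neumann algebra of bounded weakly measurable $W\colon\partial D\to\End V$, modulo null sets, such that $W(\gamma\xi)=\rho(\gamma)W(\xi)\rho(\gamma)^*$ for $\gamma\in\Gamma$.

Suppose $E$ is polystable. In a trivialization as in (iv), $\gamma$ acts through $j_\gamma a_\gamma$, where $a_\gamma$ and $a_\gamma^{-1}$ are bounded holomorphic functions. They have strong nontangential limits almost everywhere. A {\sl subbundle at infinity} is a measurable field of closed subspaces $V_\xi\subset V$, $\xi\in\partial D$, with $V_{\gamma\xi}=a_\gamma(\xi)V_\xi$ almost everywhere. Two trivializations as in (iv) differ by a bounded holomorphic function with bounded inverse, so this notion is intrinsic to $E$. We call $E$ {\sl stable} if it is polystable and its only subbundles at infinity are $0$ and $V$.

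\begin{thm}
(a) Passing to boundary values gives a bijection between the metrics of curvature $\mu$ on $E_\rho$ and the positive invertible elements of $\cM_\rho$. A polystable bundle is stable if and only if its metric of constant curvature is unique up to a scalar.

(b) The map $\rho\mapsto E_\rho$ induces a bijection between unitary equivalence classes of $\mu$--representations with $\cM_\rho=\bC$ and isomorphism classes of stable bundles of slope $\mu$.
\end{thm}

When $\dim V<\infty$, the algebra $\cM_\rho$ is the commutant of $\rho$, and (b) is the classical correspondence. In infinite rank irreducibility is too weak. Liu and Ma [LM2, Section 8] found that it does not imply that $E_\rho$ is simple, and in Proposition 7.2 we shall see that inequivalent irreducible representations can have isomorphic bundles.

For bundles of finite rank, Donaldson and Uhlenbeck and Yau [Do2, UY] extended the theorem of Narasimhan and Seshadri to higher dimensions. Their criterion involves only the bundle and the K\"ahler class. No criterion of that kind exists for Hilbert bundles. Recall that the mean curvature is the contraction of the curvature with the K\"ahler form.

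\begin{thm}
On $X\times X$ there are a Hilbert bundle $E$, cohomologous K\"ahler forms $\omega,\omega'$, and an $\eta>0$ with the following properties. The bundle has a metric whose mean curvature with respect to $\omega$ is zero. It has no metric whose mean curvature with respect to $\omega'$ lies between $\lambda-\eta$ and $\lambda+\eta$, for any $\lambda\in\bR$.
\end{thm}

The known proofs in finite rank use traces and compactness, and we have neither. We start from the perturbed equation of [UY], which we solve in operator norm in Section 3. The main point, in Section 4, is that the size of its solution is controlled by holomorphic sections, and that stability produces such sections by duality. As the perturbation is removed, the solutions may only converge weakly. Their weak limits give a subsolution and a supersolution, and in Section 5 we find a solution between them by repeatedly solving Lempert's Dirichlet problem.

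\section{Basic estimates}

We write $C$ for constants that may change from line to line. Scalar elliptic estimates apply to operator valued functions $P$ through the functions $\langle Pv,w\rangle$, cf.~[L, Section 2] and [W].

If $H$ is a $C^2$ metric and $t$ a holomorphic section, then off the zeros of $t$
\[
\Delta\log|t|_H^2\ge-H(K^Ht,t)/|t|_H^2, \tag{2.1}
\]
with equality where the Chern derivative $t_z+P^{-1}P_zt$ vanishes. Following [L], we call a continuous metric seminegative if $|t|^2$ is subharmonic for all local holomorphic sections $t$, and semipositive if its dual is seminegative. For $C^2$ metrics these mean $K\le0$ and $K\ge0$.

\begin{lem}[Lempert]
Let $\Omega\subset\bC$ be a disc. A continuous metric on $\partial\Omega\times V$ extends to a continuous metric $P_0$ over $\overline\Omega$ with $P_0=F^*F$ on $\Omega$, where $F\colon\Omega\to\GL(V)$ is holomorphic. If $P$ is a continuous metric over $\overline\Omega$, seminegative on $\Omega$, and $P\le P_0$ on $\partial\Omega$, then $P\le P_0$ on $\Omega$. For semipositive $P$ the same holds with the inequalities reversed.
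\end{lem}

The first statement is [L, Theorem 1.1]. The second is the maximum principle for the subharmonic functions $\langle PF^{-1}v,F^{-1}v\rangle$, and the third is its dual. We also recall that any flat metric over a disc can be written as $F^*F$ in a holomorphic trivialization, by passing to a parallel frame.

\begin{lem}
Let $0<\alpha<1$ and $b\ge1$. The $C^2$ metrics $H$ on $E$ with $b^{-1}h\le H\le bh$ and $-b\le K^H\le b$ form a bounded set in $C^{1,\alpha}$.
\end{lem}

\begin{proof}
Cover $X$ by finitely many coordinate discs $\Omega_j\Subset\Omega_j'$, with $E$ trivial near $\overline{\Omega_j'}$. Let $P$ represent $H$ and let $N=\max_j\sup_{\Omega_j}\|\nabla P\|$. Then $\|\nabla P\|\le C(1+N)$ on $\Omega'_j$, and the bound on curvature gives $\|P_{z\bar z}\|\le C(1+N)^2$ there.

Let $w\in\Omega_j$, let $r$ be small, and let $P_0=F^*F$ be the flat extension to the disc $|z-w|<r$ of the boundary values of $P$. The metrics $e^{\pm C(|z-w|^2-r^2)}P$ are seminegative and semipositive, respectively. Hence $\|P-P_0\|\le Cr^2$ by Lemma 2.1. Since $\|F\|\le C$, Cauchy's estimate gives
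\[
\|P(z)-P(w)\|\le C(r^2+|z-w|/r),\qquad |z-w|\le r/2.
\]
Taking $r=|z-w|^{1/3}$ we find $\|P(z)-P(w)\|\le C|z-w|^{2/3}$ for $z$ near $w$. The interior gradient estimate for Poisson's equation, on a disc of small radius $r$ about $w$, now yields
\[
N\le C\big(r^{-1/3}+r(1+N)^2\big).
\]
If $N$ is large, the choice $r=N^{-3/2}$ gives $N\le CN^{1/2}$. So $N$ is bounded. Then $P_{z\bar z}$ is bounded, and the $C^{1,\alpha}$ estimate follows.
\end{proof}

\begin{lem}
If (iv) of Theorem 1.1 holds, then $c^\pm(\mu\pm\delta)\le aB(\delta)$ for $\delta>0$, where
\[
B(\delta)=2\int_0^1(1-r^2)^{\delta/2-1}dr,\qquad\lim_{\delta\searrow0}\delta B(\delta)=2.
\]
\end{lem}

\begin{proof}
By duality it suffices to treat $c^+$. Let $\varphi\colon L\to f^*E$ with $\mu(L)\ge\mu+\delta$. The form of (iv) is preserved by automorphisms of $D$, if we multiply the frame by a power of the derivative. So it suffices to estimate $\varphi$ at the point under $0\in D$. Trivialize the pullback of $L$ so that its metric is $(1-|z|^2)^{\mu(L)}$. Then $\varphi$ becomes a $V$ valued function that tends to $0$ at $\partial D$, and
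\[
|\varphi_{\bar z}|_V\le a^{1/2}(1-|z|^2)^{\delta/2-1}\sup_Y|\dbar\varphi|.
\]
The claim follows from the formula $\varphi(0)=-\int_D(\pi z)^{-1}\varphi_{\bar z}\,dxdy$.
\end{proof}

\begin{lem}
If $E$ has a metric $H$ with $K^H\ge a$, there is a $C$ such that $M_E(n,k)\le C^{n+|k|}$ whenever $n\ge1$ and $na+k\ge4$.
\end{lem}

\begin{proof}
This is H\"ormander's argument. Changing the metric on $E$ changes $M_E(n,k)$ by at most a factor $C^n$, so we may use $H$. The bundle $E'=\Sym^nE\otimes A^k$ has curvature $\ge4$. Given $p\in X$, the bundle $E''=E'\otimes\cO(-p)$ has curvature $\ge3$, and $(E'')^*\otimes T^*X$ has curvature $\le-1$. Integration by parts gives $\|\varphi\|_{L^2}\le\|\dbar\varphi\|_{L^2}$ for smooth sections of the latter. By the Riesz representation theorem and Weyl's lemma, any smooth $E''$ valued $(0,1)$ form $\beta$ is therefore $\dbar u$ with $u$ smooth and $\|u\|_{L^2}\le C\|\beta\|_{L^2}$. None of this involves the rank.

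Over discs of a fixed radius $E'$ has trivializations in which its metric is within a factor $C^{n+|k|}$ of a constant. In one about $p$, extend $w\in E'_p$ to a constant section $t_0$, and let $\chi$ be a cutoff function that equals $1$ near $p$. Let $s_p$ be the canonical section of $\cO(p)$, normalized by $\sup|s_p|=1$. We can arrange that $|s_p|$ is bounded below on the support of $\dbar\chi$, uniformly in $p$. Solve $\dbar u=t_0\dbar\chi/s_p$. Then $t=\chi t_0-s_pu$ is holomorphic, $t(p)=w$, and $\|t\|_{L^2}\le C^{n+|k|}|w|$. The mean value inequality in our trivializations gives a bound of the same form for $\sup|t|$.
\end{proof}

\section{A perturbed equation}

Given metrics $H,h$, define the endomorphism $S=S(H,h)$ by $H(u,v)=h(Su,v)$. It is positive and self adjoint for both metrics. If $P,Q$ represent $H,h$, then $S=Q^{-1}P$.

\begin{thm}
For every metric $h$ on $E$ and every $\var>0$ there is a unique metric $H=H_\var$ such that
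\[
K^H+\var\log S(H,h)=0. \tag{3.1}
\]
\end{thm}

In finite rank this is due to Uhlenbeck and Yau [UY], see also [LT]. We shall derive both the nonlinear and the linear estimates from one pointwise inequality. Let $\cE(H,h)$ be the hermitian form $H\big((K^H+\var\log S)\,\cdot\,,\cdot\big)$.

\begin{lem}
Let $H,H'$ be $C^2$ metrics, and let $h\le h'$. Suppose that $H\le e^mH'$ on $X$, with equality on a vector $v\in E_p\setminus\{0\}$. Then
\[
\frac{\cE(H,h)(v,v)}{H(v,v)}-\frac{\cE(H',h')(v,v)}{H'(v,v)}\ge\var m.
\]
\end{lem}

\begin{proof}
Extend $v$ to a local holomorphic section $t$ whose Chern derivative for $H'$ vanishes at $p$. The function $\log|t|^2_H-\log|t|^2_{H'}$ has a maximum at $p$, so (2.1) gives
\[
H(K^Hv,v)/H(v,v)\ge H'(K^{H'}v,v)/H'(v,v).
\]
For $0\le\tau\le1$ the form $H(S^{-\tau}\cdot,\cdot)$ is represented by the weighted geometric mean
\[
P^{1/2}(P^{-1/2}QP^{-1/2})^\tau P^{1/2}.
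\]
This mean is increasing in both $P$ and $Q$ [KA], and is homogeneous of degree $1-\tau$ in $P$. With $S'=S(H',h')$ it follows that
\[
H(S^{-\tau}v,v)\le e^{m(1-\tau)}H'(S'^{-\tau}v,v).
\]
Equality holds at $\tau=0$. Differentiating there, we obtain
\[
H((\log S)v,v)/H(v,v)\ge m+H'((\log S')v,v)/H'(v,v).
\]
The two inequalities add up to the claim.
\end{proof}

In infinite rank an extremal vector $v$ need not exist. We remedy this by Berberian's device [B]. Let $\hat V$ be a Hilbert space ultrapower of $V$. The natural map $\End V\to\End\hat V$ is an isometric unital $*$--homomorphism, and it turns every point in the spectrum of a self adjoint operator into an eigenvalue. Applied to transition functions and metrics it produces a bundle $\hat E$. It respects inequalities and commutes with the formation of $K$, $S$ and $\cE$. If $q$ is a continuous hermitian form on $E$, the supremum of $q(v,v)/H(v,v)$ over $E$ is the largest spectral value of $q$ relative to $H$ in some fiber. It is therefore attained on $\hat E$, and we can apply Lemma 3.2 there.

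\begin{proof}[Proof of Theorem 3.1]
Suppose $H,H'$ solve (3.1) for $h\le h'$. Lemma 3.2, with the least admissible $m$, gives $m\le0$, that is, $H\le H'$. This proves uniqueness. Since (3.1) is invariant under multiplying $H$ and $h$ by the same constant, it also shows that
\[
b^{-1}h\le h'\le bh\quad\text{implies}\quad b^{-1}H\le H'\le bH. \tag{3.2}
\]

Any metric $H^0$ solves (3.1) for $h^0=H^0(\exp(K^{H^0}/\var)\,\cdot\,,\cdot)$. Put $h^\tau=(1-\tau)h^0+\tau h$ and fix $\alpha\in(0,1)$. Let $T\ni0$ be the set of $\tau\in[0,1]$ for which (3.1), with $h^\tau$, has a $C^{2,\alpha}$ solution $H^\tau$. Locally the equation reads
\[
P_{z\bar z}=P_{\bar z}P^{-1}P_z+\var(1-|z|^2)^{-2}P\log(Q^{-1}P), \tag{3.3}
\]
so such solutions are smooth. We will show that $T$ is closed and open.

By (3.2) the metrics $H^\tau$ are uniformly equivalent to $H^0$, and so their curvatures are bounded. Lemma 2.2 bounds them in $C^{1,\alpha}$, and then (3.3) bounds them in $C^{2,\alpha}$. If $\tau_j\in T$ converge, then $H^{\tau_j}$ is a Cauchy sequence in $C^0$ by (3.2), hence in $C^2$ by interpolation. Its limit is a $C^{2,\alpha}$ solution. Thus $T$ is closed.

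Now let $\tau\in T$ and $H=H^\tau$. The map $\cE$, from pairs of $C^{2,\alpha}$ metrics to $C^\alpha$ hermitian forms, is smooth. By the implicit function theorem it suffices to prove that its derivative $\cL$ in the first variable, at $(H,h^\tau)$, is invertible. In local trivializations $\cL$ is $-\Delta$ plus an operator of order one with smooth coefficients.

Let $q$ be a $C^{2,\alpha}$ hermitian form, and $a=\sup q(v,v)/H(v,v)$. Take $v\in\hat E$ with $H(v,v)=1$ and $q(v,v)=a$. For small $s>0$ apply Lemma 3.2 to $H+sq$ and $H$, with $e^m=1+sa$. We get
\[
\cE(H+sq,h^\tau)(v,v)\ge\var(1+sa)\log(1+sa),
\]
whence $(\cL q)(v,v)\ge\var a$. The same applies to $-q$. With sup norms taken relative to $H$, we conclude that
\[
(\var+N)\|q\|_{C^0}\le\|(\cL+N)q\|_{C^0},\qquad N\ge0.
\]
By Schauder's estimate $\|q\|_{C^{2,\alpha}}\le C\|(\cL+N)q\|_{C^\alpha}$, locally uniformly in $N\ge0$. The linear method of continuity [GT, Theorem 5.2] thus reduces our task to showing that $\cL+N$ is onto for one $N$.

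Choose a finite partition of unity $\chi_j$ subordinate to trivializing discs, and cutoff functions $\chi_j'$ in these discs that equal $1$ on the support of $\chi_j$. Put
\[
R_Nq=\sum_j\chi_j'(N-\Delta)^{-1}(\chi_jq).
\]
Here the scalar resolvent of $X$ is applied to the operator valued function that represents $\chi_jq$ in the $j$th trivialization. The resolvent has norm $1/N$ on $C^0$. For $\alpha<\alpha'<1$ it is therefore bounded from $C^0$ to $C^{1,\alpha'}$, uniformly in $N\ge1$. By interpolation, its norm from $C^0$ to $C^{1,\alpha}$ tends to $0$. Now $(\cL+N)R_Nq-q$ is a sum of first order operators, independent of $N$, applied to $(N-\Delta)^{-1}(\chi_jq)$. So $(\cL+N)R_N$ tends to the identity of $C^\alpha$ in norm, and $\cL+N$ is onto for large $N$.
\end{proof}

From now on we write $S_\var=S(H_\var,h)$. Equation (3.1) is compatible with duals and tensor products. Thus $H_\var^*$ solves it on $E^*$ for $h^*$, and the metric induced by $H_\var$ solves it on $\Sym^nE$ for the metric induced by $h$.

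\section{Slopes}

Let $t$ be a local holomorphic section of $E$. Since $H_\var(S_\var^{-1}t,t)=|t|_h^2$, Jensen's inequality for the spectral measure of $S_\var$ gives
\[
H_\var((\log S_\var)t,t)/|t|^2_{H_\var}\ge\log\big(|t|^2_{H_\var}/|t|_h^2\big).
\]
Combining this with (2.1) and (3.1), we obtain the scalar inequality
\[
\Delta\log|t|^2_{H_\var}\ge\var\log\big(|t|^2_{H_\var}/|t|^2_h\big). \tag{4.1}
\]
We shall use it in two ways.

\begin{prop}
If $M=M_E(n,k)<\infty$, then $H_\var\le e^{k/(n\var)}M^{2/n}h$.
\end{prop}

\begin{proof}
For holomorphic sections $t$ of $\Sym^nE\otimes A^k$, inequality (4.1) holds with $k$ subtracted from the right hand side. Evaluating it where $|t|_{H_\var}$ is largest, we get $\sup|t|^2_{H_\var}\le e^{k/\var}\sup|t|^2_h$. Given $v\in E_p$, choose $t$ so that $t(p)$ is $v^{\otimes n}$ tensored with a unit vector, and $\sup|t|_h\le M|v|_h^n$. Then $|v|_{H_\var}^{2n}\le e^{k/\var}M^2|v|_h^{2n}$.
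\end{proof}

The second way uses sections over the universal cover. Twisting there by line bundles of arbitrary real curvature is in the spirit of Gromov [G].

\begin{lem}
Suppose $c=c^-(\lambda)<\infty$, and let $v$ be in the fiber of $E$ under $0\in D$. Then the pullback of $E$ to $D$ has a holomorphic section $t$ with $t(0)=v$ and
\[
\int_D|t|_h\,(1-|z|^2)^{-1-\lambda/2}\,\frac{dxdy}{\pi|z|}\le c|v|_h. \tag{4.2}
\]
\end{lem}

\begin{proof}
Let $\varphi$ be a smooth section of the pullback of $E^*$, supported in a disc $D'\Subset D$. As $\Gamma$ is residually finite, $D'$ embeds in finite unramified covers $Y$ of arbitrarily large genus. On $Y$ choose a line bundle $L$ whose slope $\lambda'$ satisfies $0\le\lambda-\lambda'\le1/(g(Y)-1)$. Over $D'$ it is isometric to the trivial bundle with metric $(1-|z|^2)^{\lambda'}$. Extended by zero, $\varphi$ is thus a homomorphism $f^*E\to L$. Applying (1.1) and letting $g(Y)\to\infty$, we find
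\[
|\varphi(0)|\le c\,\sup_D\,(1-|z|^2)^{1+\lambda/2}|\varphi_{\bar z}|.
\]

Consider the space of compactly supported continuous sections $\psi$ of $E^*$ over $D$, with the norm $\sup(1-|z|^2)^{1+\lambda/2}|\psi|$. By the Hahn--Banach theorem it carries a linear form $\ell$ of norm $\le c|v|_h$ such that $\ell(\varphi_{\bar z})=\varphi(0)v$ for all $\varphi$ as above. Since $V$ is reflexive, in a local trivialization $\ell$ defines a $V$ valued distribution $T$, and $T_{\bar z}=-v\delta_0$. By Weyl's lemma $T=-t/(\pi z)$, where $t$ is holomorphic and $t(0)=v$.

These local functions $t$ form a section over $D$. Finite sums of scalar test functions times local constant sections are dense, so $\ell(\psi)=-\int_D\psi(t)(\pi z)^{-1}dxdy$ for all $\psi$. The norm of this linear form is the integral in (4.2).
\end{proof}

\begin{prop}
Let $\mu\in\bR$, $\delta>0$ and $\var=\delta(2+\delta)/4$. If $c=c^-(\mu-\delta)<\infty$, then
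\[
e^{\mu/\var}H_\var\le(\var c)^2h.
\]
\end{prop}

\begin{proof}
Given $v\in E\setminus\{0\}$, choose the uniformization so that $v$ lies under $0\in D$. Take $t$ as in Lemma 4.2, with $\lambda=\mu-\delta$, and put
\[
u=e^{\mu/(2\var)}|t|_{H_\var}(1-|z|^2)^{-\mu/2},\qquad w=|t|_h(1-|z|^2)^{-\mu/2}.
\]
Since $\Delta\log(1-|z|^2)=-1$, (4.1) says that $\Delta\log u\ge\var\log(u/w)$. Hence
\[
\Delta u\ge u\,\Delta\log u\ge\var u\log(u/w)\ge\var(u-w). \tag{4.3}
\]
The zeros of $t$ are isolated and $u$ is locally Lipschitz, so $\Delta u\ge\var(u-w)$ holds on all of $D$ in the sense of distributions.

Let $s=1+\delta/2$, so that $\var=s(s-1)$. The Green function of $\var-\Delta$ with pole at $0$ is
\[
G(z)=\frac1{4\pi}\int_0^1\frac{(\xi(1-\xi))^{s-1}}{(\xi+r)^s}\,d\xi,\qquad r=\frac{|z|^2}{1-|z|^2},
\]
see [I, Chapter 1]. Here $\xi/(\xi+r)\le1-|z|^2$, and the hyperbolic gradient of $r$ has length $\sqrt{r(1+r)}$. It follows that
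\[
4\pi G\le(1-|z|^2)^{s-1}\log|z|^{-2}\le\frac{(1-|z|^2)^s}{|z|},\qquad 4\pi|\nabla G|\le s\,\frac{(1-|z|^2)^s}{|z|}.
\]
Therefore (4.2) implies
\[
\int_DwG\,d\sigma\le c|v|_h,\qquad\int_Dw|\nabla G|\,d\sigma<\infty. \tag{4.4}
\]

Let $\chi_R$ be a cutoff function that equals $1$ on the hyperbolic disc of radius $R$ about $0$ and vanishes outside radius $R+1$, with $\nabla\chi_R$ and $\Delta\chi_R$ bounded independently of $R$. Integrating (4.3) against $\chi_RG\,d\sigma$ gives
\[
u(0)\le\var\int_DwG\,d\sigma+C\int_{R\le\operatorname{dist}(0,z)\le R+1}u\,(G+|\nabla G|)\,d\sigma.
\]
The ratio $u/w$ is bounded, because $X$ is compact. By (4.4) the last integral tends to $0$ as $R\to\infty$. Thus $e^{\mu/(2\var)}|v|_{H_\var}=u(0)\le\var c|v|_h$.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
Denote the two suprema in the theorem by $a_1$ and $a_2$. Lemma 2.4 gives $a_1\le a_2$.

To see that $a_2\le\mu_{\min}$, suppose $M=M_E(n,-k)<\infty$. Let $\varphi\colon f^*E\to L$ be nonzero, with $\mu(L)\le k/n-\delta$, and write $\|\ \|$ for sup norms. Choose a point of $Y$ and a unit vector $v$ there with $|\varphi v|=\|\varphi\|$. Choose a holomorphic section $t$ of $\Sym^nE\otimes A^{-k}$ through $v^{\otimes n}$ tensored with a unit vector, with $\|t\|\le M$. Then $\psi=\varphi^{\otimes n}(f^*t)$ is a section of a line bundle of slope $\le-n\delta$. Lemma 2.3, for the trivial line bundle, gives
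\[
\|\varphi\|^n\le\|\psi\|\le B(n\delta)\|\dbar\psi\|\le B(n\delta)\,nM\|\varphi\|^{n-1}\|\dbar\varphi\|.
\]
So $c^-(k/n-\delta)<\infty$ for all $\delta>0$, and $a_2\le\mu_{\min}$.

Finally let $\lambda<\mu_{\min}$, so that $c=c^-(\lambda)<\infty$. Apply Proposition 4.3 with $\mu=\lambda+\delta$. Once $\var c\le1$, it gives $\log S_\var\le-\mu/\var$. Hence $K^{H_\var}=-\var\log S_\var\ge\lambda$ for all small $\var$, and $\mu_{\min}\le a_1$.

The same argument on $E^*$ shows that if $\lambda>\mu_{\max}$, then $K^{H_\var}\le\lambda$ for all small $\var$. It follows that $\mu_{\min}\le\mu_{\max}$. Both numbers are finite, since $K^h$ is bounded, and for small $\var$ the metric $H_\var$ satisfies both of the required bounds. The last two statements follow from what we have proved for $E$ and $E^*$, together with Lemma 2.4.
\end{proof}

\section{Constant curvature}

The next result replaces the Arzel\`a--Ascoli theorem. Its proof is a form of Schwarz's alternating method; for Perron processes with norms as unknowns see Coifman and Semmes [CS].

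\begin{prop}
Let $H_j$ be metrics on $E$ with $b_j^{-1}h\le H_j\le b_jh$, where $b_j\to b<\infty$. If $K^{H_j}\to\mu$ uniformly, then $E$ has a metric $H$ with $K^H=\mu$ and $b^{-2}h\le H\le b^2h$.
\end{prop}

\begin{proof}
Call a continuous metric a subsolution if it becomes seminegative when multiplied locally by $(1-|z|^2)^{-\mu}$, and a supersolution if it becomes semipositive. This does not depend on the choice of the local coordinate $z$, as $1-|\gamma z|^2=|\gamma'(z)|(1-|z|^2)$.

Fix a free ultrafilter on the integers $j$, and let $H_-(u,v)$ be the limit of $H_j(u,v)$ along it. By Lemma 2.2 the $H_j$ are uniformly Lipschitz in norm. So $H_-$ is a continuous metric, and $b^{-1}h\le H_-\le bh$. If $t$ is a holomorphic section over a small coordinate disc, the functions
\[
e^{\eta_j|z|^2}(1-|z|^2)^{-\mu}|t|^2_{H_j}
\]
are subharmonic for suitable $\eta_j\to0$. They converge locally uniformly along the ultrafilter, so $H_-$ is a subsolution. Taking the limit of the dual metrics $H_j^*$ and dualizing back, we similarly obtain a supersolution $H_+$ with $b^{-1}h\le H_+\le bh$. In particular $H_-\le b^2H_+$.

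Cover $X$ by coordinate discs $\Omega_1,\dots,\Omega_m$, with $E$ trivial near their closures. Given a subsolution $k\le b^2H_+$, let $B_ik$ be the metric that agrees with $k$ outside $\Omega_i$, is continuous, and has curvature $\mu$ in $\Omega_i$. By Lemma 2.1 it exists, and
\[
k\le B_ik\le b^2H_+.
\]
It is again a subsolution. Indeed, the required sub--mean value inequalities on small circles are clear off $\partial\Omega_i$. At points of $\partial\Omega_i$ they follow from those for $k$, because $B_ik\ge k$ with equality at the center.

Start with $H_-$ and apply $B_1,\dots,B_m$ cyclically. We obtain an increasing sequence of metrics between $b^{-1}h$ and $b^3h$. In each fiber it converges in the strong operator topology; call the limit $\tilde H$.

On $\Omega_i$ a subsequence has the form $(1-|z|^2)^\mu P_\nu$, where $P_\nu=F_\nu^*F_\nu$ and the $F_\nu$ are holomorphic and uniformly bounded. By Cauchy's estimates the derivatives of $P_\nu$ of each order are locally uniformly bounded in norm. Let $P$ be the strong limit of $P_\nu$. For $v\in V$, equicontinuity and interpolation show that $P_\nu v\to Pv$ locally uniformly with all derivatives. The derivatives of $P$ inherit the norm bounds, so $P$ is smooth in norm. Also $P_\nu^{-1}\to P^{-1}$ strongly, and multiplication is strongly continuous on bounded sets. Hence the equation
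\[
(P_\nu)_{z\bar z}=(P_\nu)_{\bar z}P_\nu^{-1}(P_\nu)_z
\]
passes to the limit. Thus $\tilde H$ is smooth and has curvature $\mu$ on every $\Omega_i$, and $H=b^{-1}\tilde H$ will do.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
Suppose $H$ is as in (i) and $a^{-1}h\le H\le ah$. On $D$ the metric $(1-|z|^2)^{-\mu}H$ is flat, and in a parallel frame (iv) holds with this $a$. By Lemma 2.3, (iv) implies (ii) and $\kappa\le a$. Lemma 2.4, applied to $E$ and $E^*$, shows that (i) implies (iii).

For the converses we use the metrics $H'_\var=e^{\mu/\var}H_\var$, which satisfy
\[
K^{H'_\var}=\mu-\var\log S(H'_\var,h). \tag{5.1}
\]
If (ii) holds, then $\kappa<\infty$. Assume only this, and choose $\delta_j\to0$ that realize the lower limit defining $\kappa$. Put $\var_j=\delta_j(2+\delta_j)/4$. Proposition 4.3, for $E$ and for $E^*$, gives
\[
b_j^{-1}h\le H'_{\var_j}\le b_jh,\qquad b_j\to\kappa^2.
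\]
By (5.1) the curvatures tend to $\mu$ uniformly. Proposition 5.1 now yields (i), with $\kappa^{-4}h\le H\le\kappa^4h$.

If (iii) holds, apply Proposition 4.1 to $E$ and $E^*$, and let $n\to\infty$ with $\var$ fixed. The result is $C^{-2}h\le H'_\var\le C^2h$ for all $\var>0$. Again (5.1) and Proposition 5.1 yield (i).
\end{proof}

\section{Boundary values}

In this section $V$ is separable. Let $\mathcal G$ be the group of holomorphic $F\colon D\to\GL(V)$ such that $F$ and $F^{-1}$ are bounded. We need the following factorization theorem, see [De] and [SzF, Chapter V]. If $W\colon\partial D\to\End V$ is weakly measurable and $b^{-1}\le W\le b$ for some $b$, then $W=F^*F$ almost everywhere on $\partial D$, with some $F\in\mathcal G$.

If $F,F_1\in\mathcal G$ satisfy $F^*F=F_1^*F_1$ on $\partial D$, then the same holds in $D$. Indeed, $F_1F^{-1}$ and its inverse have unitary boundary values. So both are contractions at every point of $D$, and therefore unitary. We recall also that a holomorphic function with unitary values is constant.

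\begin{proof}[Proof of Theorem 1.3]
(a) A metric of curvature $\mu$ on $E_\rho$ lifts to $(1-|z|^2)^\mu F^*F$ with a holomorphic $F$, unique up to a constant unitary factor. Since $X$ is compact, $F\in\mathcal G$. Conversely, for $F\in\mathcal G$ this expression descends to $E_\rho$ exactly when
\[
\rho(\gamma)^*(F^*F)(\gamma z)\rho(\gamma)=(F^*F)(z),\qquad\gamma\in\Gamma,\ z\in D.
\]
Compare $F$ with $F_1=(F\circ\gamma)\rho(\gamma)$. By the remarks above, this condition holds if and only if $W=F^*F|\partial D$ is in $\cM_\rho$. Those remarks also show that $W$ determines the metric, and that every positive invertible $W\in\cM_\rho$ occurs.

By Theorem 1.1 a polystable $E$ has a metric of curvature $\mu$. Trivialize its pullback so that this metric is $(1-|z|^2)^\mu\langle\,,\rangle$. Each $\gamma$ then acts through $j_\gamma$ times a holomorphic unitary function, which must be constant. So $E\cong E_\rho$ for some $\rho$. The subbundles at infinity of $E_\rho$ are the ranges of the projections in $\cM_\rho$. Hence $E_\rho$ is stable if and only if $\cM_\rho=\bC$, which is to say that its metric of curvature $\mu$ is unique up to a scalar.

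(b) It remains to prove injectivity. Let $\Phi\colon E_\rho\to E_{\rho'}$ be an isomorphism of stable bundles. By (a), a multiple of $\Phi$ is an isometry. Its lift to $D$ is a constant unitary operator that intertwines $\rho$ and $\rho'$.
\end{proof}

The Poisson integral $\tilde W$ of $W\in\cM_\rho$ is a bounded harmonic function with $\tilde W(\gamma z)=\rho(\gamma)\tilde W(z)\rho(\gamma)^*$. If $\dim V<\infty$, then $\operatorname{tr}\tilde W^*\tilde W$ is subharmonic on $X$, and so $\tilde W$ is constant. Thus $\cM_\rho$ is the commutant of $\rho$, as claimed in the introduction.

There are stable bundles of infinite rank of every slope. In terms of standard generators of $\Gamma$, a $\mu$--representation amounts to unitary operators $A_1,B_1,\dots,A_g,B_g$ whose product of commutators is a certain scalar, determined by $\mu$. Take $V=V_1\otimes V_2$. For $i=1,2$ let $A_i,B_i$ act irreducibly on $V_i$ with scalar commutator, the first commutator not being a root of unity, and let the other generators act as the identity. Then $\dim V=\infty$, $\rho$ is irreducible, and conjugation by $\rho$ factors through $\mathbb Z^4$. Bounded harmonic functions on abelian covers of $X$ are constant [LS], so $\cM_\rho=\bC$.

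\section{Counterexamples}

We first show why the definitions could not be copied from finite rank. Let $E_0$ be the flat bundle of the regular representation on $\ell^2(\Gamma)$.

\begin{prop}
Let $E=E_0\oplus(E_0\otimes A)$. All nonzero subbundles of $E$ of finite rank have slope $<0$, and all its nonzero quotient bundles of finite rank have slope $>1$. Yet $\mu_{\min}=0$ and $\mu_{\max}=1$, so $E$ is not semistable.
\end{prop}

\begin{proof}
Let $E'$ be a stable bundle of finite rank and slope $\lambda$, with its metric of constant curvature. A nonzero holomorphic map $E'\to E_0$ gives a nonzero holomorphic section of $(E')^*$ over $D$ that is square integrable for $d\sigma$. This is a vector valued holomorphic function $t\not\equiv0$ with $\int_D|t|^2(1-|z|^2)^{-\lambda-2}dxdy<\infty$, which forces $\lambda<-1$. Every bundle of finite rank contains a stable subbundle of at least the same slope, and $E_0^*\cong E_0$. This proves the statements on subbundles and quotients. The summands of $E$ have curvature $0$ and $1$, and the constants $c^\pm$ of $E$ are finite exactly when those of both summands are. Hence $\mu_{\min}=0$ and $\mu_{\max}=1$.
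\end{proof}

\begin{prop}
There is a family of pairwise inequivalent irreducible unitary representations of $\Gamma$, parametrized by a circle, whose bundles are all holomorphically isomorphic.
\end{prop}

\begin{proof}
Let $\gamma_0$ generate a maximal cyclic subgroup $\Lambda\subset\Gamma$, and let $\rho_\chi$ be induced from a unitary character $\chi$ of $\Lambda$. Apart from the trivial coset, all orbits of $\gamma_0$ in $\Gamma/\Lambda$ are infinite. So $\rho_\chi(\gamma_0)$ has a single eigenline, with eigenvalue $\chi(\gamma_0)$, and this line is cyclic for $\rho_\chi$. It follows that the $\rho_\chi$ are irreducible and inequivalent.

The character defines a flat line bundle $L_\chi$ over the annulus $D/\Lambda\cong\{1<|w|<R\}$. A fiber of $E_{\rho_\chi}$ is the $\ell^2$ sum of the fibers of $L_\chi$ above it. For a suitable real $\tau$, $w^\tau$ is a holomorphic section of $L_\chi$ whose norm lies between positive constants. Multiplication by it is an isomorphism $E_{\rho_1}\to E_{\rho_\chi}$.
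\end{proof}

The proof of Theorem 1.4 rests on the following construction. We identify functions on $X$ with their lifts to $D$.

\begin{lem}
There are a smooth $\psi\colon X\to\bR$ and a holomorphic $\beta\colon D\to\bC$, with $(1-|z|^2)\beta'$ bounded, such that $a=(1-|z|^2)^2\beta'\psi_{\bar z}$ has this property: as $T\to\infty$, $e^{T\Delta}a$ converges uniformly on $D$ to a constant $a_\infty\ne0$.
\end{lem}

\begin{proof}
Take any nonconstant $\psi$. Its Berezin transform
\[
w\mapsto\frac1\pi\int_D\psi(z)\frac{(1-|w|^2)^2}{|1-\bar wz|^4}\,dxdy
\]
is not constant, because the transform is injective and fixes constants [HKZ, Chapter 2]. The transform commutes with automorphisms of $D$. We can therefore choose the uniformization so that its differential at $0$ is not zero, which means $\int_D\psi(z)z\,dxdy\ne0$. For $z\in D$ and $\xi\in\partial D$ put
\[
\theta(z,\xi)=\sum_{\gamma\in\Gamma}\big(1-\gamma(z)\overline{\gamma(\xi)}\big)\gamma'(z).
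\]
We have $|1-\gamma(z)\overline{\gamma(\xi)}|=|\gamma'(z)\gamma'(\xi)|^{1/2}|z-\xi|$. So for $z$ in a compact set, the term with $\gamma^{-1}(0)=p$ is at most $C(1-|p|)^2/|\xi-p|$. This is comparable to the integral of $|\xi-z|^{-1}dxdy$ over a small hyperbolic disc about $p$, and these discs are disjoint. Hence the series converges uniformly in $\xi$ and locally uniformly in $z$.

Thus $\theta$ is continuous, it is holomorphic in $z$, and $\theta(\gamma z,\gamma\xi)\gamma'(z)=\theta(z,\xi)$. Identify $(z,\xi)$ with the unit vector at $z$ that points to $\xi$. Then
\[
(1-|z|^2)|\theta|\qquad\text{and}\qquad b=(1-|z|^2)^2\theta\,\psi_{\bar z}
\]
are continuous functions on the compact unit tangent bundle of $X$. The Liouville measure is $d\sigma(z)$ times harmonic measure in $\xi$ as seen from $z$, and the latter averages $\overline{\gamma(\xi)}$ to $\overline{\gamma(z)}$. Unfolding the sum, we see that the integral of $b$ is
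\[
4\int_D(1-|z|^2)\psi_{\bar z}\,dxdy=4\int_D\psi(z)z\,dxdy\ne0.
\]
Let $a_\infty$ be the mean of $b$, and define $\beta$ by $\beta'=\theta(\cdot,1)$. Then $a=b(\cdot,1)$.

Consider a hyperbolic circle of large radius $R$ in $D$. Outside a subset of small angular measure, the direction from its points to $1\in\partial D$ is close to the inward normal. By homogeneity this is uniform in the center. As $R\to\infty$, the normals to such circles become equidistributed in the unit tangent bundle of $X$, uniformly in the center; this is a standard consequence of mixing, see [EM]. So the means of $a$ over circles of radius $R$ tend to $a_\infty$ uniformly. The heat kernel is radial and its mass escapes to infinity as $T\to\infty$, whence the lemma.
\end{proof}

\begin{proof}[Proof of Theorem 1.4]
Let $Z=X\times X$, let $\omega=d\sigma_1+d\sigma_2$ be the product K\"ahler form, and for small $\tau>0$ put
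\[
\omega_\tau=\omega+\tau\,i\partial\dbar\big(\psi(z_1)\psi(z_2)\big).
\]
The Laplacian of $\omega_\tau$ is $\Delta_\tau u=4\,i\partial\dbar u\wedge\omega_\tau/\omega_\tau^2$. We normalize mean curvature so that for a line bundle with metric $e^{-u}$ it is $\Delta_\tau u$. On $D^2$ consider
\[
\phi=\re\beta(z_1)\overline{\beta(z_2)},
\]
and let $L$ be the trivial line bundle with metric $e^{-\phi}$.

Let $E_1\to Z$ have as fibers the $\ell^2$ sums of the fibers of $L$ above them. To see that this is a Hilbert bundle, take a small bidisc in $Z$. Over its lift centered at $p\in D^2$, the function $\phi$ differs by a pluriharmonic function from
\[
\phi_p=\re\big(\beta(z_1)-\beta(p_1)\big)\overline{\big(\beta(z_2)-\beta(p_2)\big)}.
\]
So $L$ has a holomorphic frame there of squared norm $e^{-\phi_p}$. Since $(1-|z|^2)\beta'$ is bounded, the $\phi_p$ and their derivatives are bounded on the bidisc, uniformly over the lifts. These frames trivialize $E_1$. The transition functions are diagonal, with uniformly bounded holomorphic entries, and the metric is smooth in norm. As $\Delta_0\phi=0$, the bundle $E=E_1\oplus\cO$ has mean curvature zero with respect to $\omega$.

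The form $\partial\dbar\phi$ has only mixed terms, and a direct computation gives
\[
\Delta_\tau\phi=-\tau q+O(\tau^2),\qquad q=\tfrac12\re a(z_1)\overline{a(z_2)},
\]
uniformly on $D^2$. By Lemma 7.3, $e^{T\Delta_0}q\to|a_\infty|^2/2$ uniformly. Fix $T$ and $q_0>0$ with $e^{T\Delta_0}q\ge2q_0$, and let $v=\int_0^Te^{s\Delta_0}q\,ds$. All covariant derivatives of $q$ are bounded, and so the same is true of $v$. Since $\Delta_0v=e^{T\Delta_0}q-q$,
\[
\Delta_\tau(\phi-\tau v)=-\tau e^{T\Delta_0}q+O(\tau^2)\le-\tau q_0 \tag{7.1}
\]
once $\tau$ is small enough. Fix such a $\tau$, and let $\omega'=\omega_\tau$.

Suppose a metric on $E$ has mean curvature with respect to $\omega'$ between $\lambda-\eta$ and $\lambda+\eta$. Curvature decreases in subbundles, and the subbundle $\cO$ has degree zero. Hence $\lambda+\eta\ge0$. On the other hand, $L$ is a quotient of the pullback of $E$ to $D^2$, and curvature increases in quotients. Since any two metrics on $E$ are uniformly equivalent, the quotient metric is $e^{-(\phi-\tau v+u)}$ with $u$ smooth and bounded. Its mean curvature is $\ge\lambda-\eta\ge-2\eta$, so (7.1) gives
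\[
\Delta_\tau u\ge\tau q_0-2\eta\qquad\text{on }D^2.
\]
But $(D^2,\omega_\tau)$ is complete and has bounded curvature. By the Omori--Yau maximum principle [Y], the bounded function $u$ satisfies $\inf\Delta_\tau u\le0$. Therefore $\eta\ge\tau q_0/2$, and the theorem holds with any smaller positive $\eta$.
\end{proof}

\end{document}
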